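\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\sr}{\mathscr S}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Lie}{\mathfrak L}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\op}{Op}
\DeclareMathOperator{\supp}{supp}

\title[On the sufficiency of Mizohata's condition]{On the sufficiency of Mizohata's condition for Schr\"odinger type equations: counterexamples and the sharp decay threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

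\begin{document}

\begin{abstract}
Mizohata showed that the equation $i\partial_tu+\Delta u+b(x)\cdot\nabla u+c(x)u=0$ can be well posed in $L^2(\R^n)$ only if the integrals of $\RE b$ over segments are bounded, and that this condition suffices when $n=1$. We settle the question of its sufficiency for $n\geq2$.

The first part shows that it is not sufficient, even if an arbitrary loss of derivatives is allowed. The field $b$ can be taken real, with arbitrarily small integrals over segments, and with all derivatives $O(|x|^{-1+\eps})$ for every $\eps>0$.

The second part shows that it is sufficient when $b$ and its derivatives are $O(|x|^{-1})$. This rate cannot be multiplied by any function tending to infinity. Both parts rest on a gauge transform and on the terms beyond the first bracket in its Baker--Campbell--Hausdorff expansion.

\smallskip
\noindent\textbf{\textit{Keywords---}} Schr\"odinger type equations, Mizohata--Takeuchi condition, gauge transform, Baker--Campbell--Hausdorff formula, ill-posedness.
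\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{CP}
\partial_tu-Lu=f,\quad u(0)=u_0,\qquad L=i\big(\Delta+b(x)\cdot\nabla+c(x)\big)\ \text{ on }\R^n,
\end{equation}
where $b=(b_1,\dots,b_n)$ and $c$ are complex valued and belong to $C^\infty_b$, the space of functions that are bounded with all their derivatives. There are two classical notions of well-posedness.
\begin{itemize}
\item The problem is well posed in $L^2$ if, for some $T_0>0$, all $u_0\in L^2$ and $f\in C([0,T_0];L^2)$ give a unique solution in $C([0,T_0];L^2)$.
\item It is well posed in $H^\infty$ if the same holds with $H^\infty=\bigcap_kH^k$ in place of $L^2$.
\end{itemize}
Each implies that for some $C$ and $k$, all $T\leq T_0$ and all $u\in C^1([0,T];H^\infty)$,
\begin{equation}\label{apriori}
\norm{u(T)}_{L^2}\leq C\Big(\norm{u(0)}_{H^k}+\sup_{0\leq t\leq T}\norm{(\partial_t-L)u}_{H^k}\Big),
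\end{equation}
with $k=0$ in the first case. To see this, continue $u$ up to $T_0$ with a source constant in time and use the closed graph theorem.

A wave packet of high frequency is amplified or damped according to the circulation of $\RE b$ along its path. This leads to the quantity
\[
M(b)=\sup_{x,x'\in\R^n}\bigg|\int_{[x,x']}\RE b\cdot dx\bigg|.
\]
Following work of Takeuchi \cite{Ta74,Ta80}, Mizohata \cite{Mi81,Mi85} proved that $M(b)<\infty$ is necessary for well-posedness in $L^2$. Takeuchi had proposed this condition as a sufficient one. Mizohata obtained sufficiency for $n=1$, but for $n\geq 2$ he needed additional hypotheses. To our knowledge, it has remained open whether the condition alone suffices. The purpose of this paper is to answer this question and to find the exact decay of $b$ at which the answer changes.

The question has been approached from two sides. The first is microlocal. Ichinose \cite{Ic84} showed that well-posedness in $H^\infty$ forces the circulation over segments of length $\rho$ to be $O(\log(2+\rho))$, and that this suffices for $n=1$. Doi \cite{Do94} proved well-posedness in $L^2$ when $|\RE b(x)|$ is bounded by a decreasing integrable function of $|x|$. For $|\RE b|\lesssim\jb x^{-1}$ there is well-posedness with a finite loss of derivatives \cite{Do94,KB95}. The problem on the torus was solved by Chihara \cite{Ch02}. Related conditions govern nonlinear equations with derivatives in the nonlinearity, see \cite{KPV04,KKO25}.

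The second approach treats $b\cdot\nabla$ as a perturbation. It produced the Mizohata--Takeuchi conjecture, a weighted $L^2$ bound for the Fourier extension operator in terms of the integrals of the weight over lines. Barcel\'o, Ruiz and Vega \cite{BRV97} proved this bound for radial weights and applied it to small first order perturbations. Cairo \cite{Ca25} disproved it for general weights, by a logarithmic factor, and Cairo and Zhang \cite{CZ25} obtained a power loss on certain convex hypersurfaces. These counterexamples concern free waves rather than \eqref{CP}.

\subsection{Failure of sufficiency}
We first state Mizohata's result. Below, $\sup_\ell$ is taken over all lines and $\int_\ell$ refers to arc length.

\begin{theorem}[\cite{Mi81,Mi85}]\label{th:Miz}
If \eqref{CP} is well posed in $L^2$, then $M(b)<\infty$. The converse holds if $n=1$, or if $\sup_\ell\int_\ell|\partial^\gamma b|<\infty$ for all $|\gamma|\geq1$.
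\end{theorem}

The converse fails in every dimension $n\geq 2$. It is not restored by smallness, by absolute convergence, or by allowing a loss of derivatives.

\begin{theorem}\label{th:neg}
Let $n\geq2$, $c=0$ and $\delta>0$.
\begin{enumerate}
\item There is a real field $b$ with $M(b)\leq\delta$ and
\begin{equation}\label{almost}
|\partial^\gamma b(x)|\leq C_{\gamma,\eps}\jb x^{-1+\eps}\quad\text{for all }\gamma\in\mathbb N^n,\ \eps>0,
\end{equation}
for which \eqref{apriori} fails for every $C$, $k$ and $T_0$. Thus \eqref{CP} is well posed neither in $L^2$ nor in $H^\infty$.
\item The same holds with $M(b)\leq\delta$ replaced by $\sup_\ell\int_\ell|b|<\infty$.
\item Let $\omega:[0,\infty)\to[1,\infty)$ be non-decreasing and unbounded. There is a real field $b\in C_b^\infty$ with $M(b)\leq\delta$ and
\begin{equation}\label{omega}
|\partial^\gamma b(x)|\leq C_\gamma\,\omega(|x|)\jb x^{-1}\quad\text{for all }\gamma\in\mathbb N^n,
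\end{equation}
for which \eqref{CP} is not well posed in $L^2$.
\end{enumerate}
\end{theorem}

We add three comments.
\begin{enumerate}
\item The first point shows that Ichinose's condition is not sufficient for well-posedness in $H^\infty$ either. The exponent in \eqref{almost} is optimal, since the decay $\jb x^{-1}$ gives only a finite loss.
\item The construction is independent of \cite{Ca25}. It seems likely that Cairo's weights can be converted, by Cauchy's inequality in a complex coupling constant, into complex fields violating \eqref{apriori} with $k=0$. We do not know of a written proof. Our mechanism is different: the field $b$ itself bends the wave, and this is what gives an infinite loss.
\item We make no claim about real fields for which $\sup_\ell\int_\ell|b|$ is small.
\end{enumerate}

\subsection{The critical decay}
When $\omega$ is bounded, the loss of derivatives in \cite{Do94,KB95} can be removed exactly when Mizohata's condition holds.

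\begin{theorem}\label{th:pos}
Let $n\geq1$ and $c\in C_b^\infty$, and let $b$ be a complex field with
\begin{equation}\label{crit}
|\partial^\gamma b(x)|\leq C_\gamma\jb x^{-1}\quad\text{for all }\gamma\in\mathbb N^n.
\end{equation}
Then \eqref{CP} is well posed in $L^2$ if and only if $M(b)<\infty$. In that case, for every $k\in\R$ the flow is a group on $H^k$ and $\norm{e^{tL}}_{H^k\to H^k}\leq C_ke^{C_k|t|}$.
\end{theorem}

No smallness is assumed, and derivatives need not decay faster than $b$. An example is $b=\jb x^{-1}\sin(\jb x)\,e_1$. It has $M(b)<\infty$ by an integration by parts, but it satisfies neither Mizohata's extra hypothesis nor Doi's. The two theorems together give the threshold.

\begin{corollary}
Let $n\geq2$ and let $\omega\geq1$ be non-decreasing. The condition $M(b)<\infty$ characterizes well-posedness in $L^2$ among the fields $b\in C^\infty_b$ satisfying \eqref{omega} if and only if $\omega$ is bounded.
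\end{corollary}

\subsection{Strategy of the proof}
A first order term is classically removed by exponentiating its primitive along rays, as in \cite{Mi85} and in Tao's gauge transform \cite{Tao04}. For dispersive Burgers equations this exponential lies in a symbol class without a calculus. Said \cite{Sa21} deals with this by defining the gauge as the time one flow of the operator whose symbol is the primitive. He then computes with a finite Baker--Campbell--Hausdorff expansion
\begin{equation}\label{BCH}
e^PAe^{-P}=\sum_{j=0}^N\frac1{j!}\Lie_P^jA+\int_0^1\frac{(1-\rho)^N}{N!}\,e^{\rho P}\big(\Lie_P^{N+1}A\big)e^{-\rho P}\,d\rho,\qquad \Lie_PA=[P,A].
\end{equation}
We take this point of view from \cite{Sa21}. The condition $M(b)<\infty$ says that the first bracket can cancel the real first order term with a bounded symbol. It gives no information on the later brackets, and both theorems come from examining them.

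For Theorem \ref{th:neg}, a wave of high frequency moving along the $x_1$ axis is described by the model equation
\[
\partial_sw=i\partial_y^2w+V(s,y)w,
\]
where $s$ and $y$ are rescaled versions of $x_1$ and $x_2$, and $V$ is a real multiple of $b_1$. Suppose that $V=\partial_s\Phi$, where $\Phi$ is small and oscillates quickly in $s$. The gauge $e^{\Phi}$ removes $V$. The bracket of $\Phi$ with $\partial_y^2$ has mean zero, but the double bracket leaves the attractive potential $(\partial_y\Phi)^2$. In dimension one such a potential has a bound state, however weak it is. We thus obtain a waveguide at almost no cost in $M(b)$. We bend it into a parabola and add a weak gain inside. A line meets the guide only briefly, while the wave follows it and grows exponentially.

This averaging effect is known in physics as the imaginary Kapitza pendulum \cite{TDL13}. The second point of Theorem \ref{th:neg} uses instead the effect called gain guiding in optics.

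For Theorem \ref{th:pos}, the exact primitive varies too fast in $\xi$ for the brackets in \eqref{BCH} to improve. An energy estimate, however, only needs an inequality. We therefore replace the primitive by the largest gain available to nearby frequencies. This is a sup-convolution, a device borrowed from the theory of viscosity solutions \cite{CIL92}. Its penalty increases along outgoing rays, so its derivative has the favourable sign. After smoothing, each further bracket gains a fixed power of $|\xi|/\jb x$ and the fifth is bounded. An escape function in the manner of Doi \cite{Do94} absorbs the intermediate ones.

\section{Construction of the counterexamples}

\subsection{Proof of Theorem \ref{th:neg}}
The fields are sums of blocks with disjoint supports. We use two kinds of block: type (A), which depends on a parameter $\delta\in(0,1]$, and type (B). The next proposition is proved in the rest of this section.

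\begin{proposition}\label{prop:block}
Fix a type and an integer $N\geq1$. If $\eta>0$ is small enough, depending on $N$ and $\delta$, and $\lambda\geq\eta^{-4}$, there are a real field $b\in C_0^\infty(\R^n)$, a time $T\leq\eta^{1/2}$ and $u\in C^\infty([0,T];\sr(\R^n))$ with the following properties.
\begin{enumerate}
\item Both $b$ and $u(t)$ are supported in the slab $|x_1-\lambda|\leq\lambda/4$. Moreover $|(x_2,\dots,x_n)|\leq3$ on $\supp b$, and
\[
|\partial^\gamma b|\leq C_\gamma\lambda^{-1}\eta^{-4-|\gamma|}.
\]
\item For type (A), $M(b)\leq C_*\delta$. For type (B), $\sup_\ell\int_\ell|b|\leq C_*$.
\item We have $\norm{u(T)}_{L^2}\geq\eta^{-N}$ and, for every $k\in\mathbb N$,
\[
\norm{u(0)}_{H^k}+\sup_{0\leq t\leq T}\norm{(\partial_t-i\Delta-ib\cdot\nabla)u}_{H^k}\leq C_{k,N,\delta}\,\lambda^k.
\]
\end{enumerate}
The constants $C_*$ and $C_\gamma$ are independent of $N,\delta,\eta,\lambda$, and $C_{k,N,\delta}$ is independent of $\eta,\lambda$.
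\end{proposition}

We choose blocks $(b^j,u^j,T_j)$, $j\geq4$, successively, with $\eta_j\to0$ and $\lambda_{j+1}\geq4\lambda_j$, and we put $b=\sum_jb^j$. The slabs are disjoint, so $b\cdot\nabla u^j=b^j\cdot\nabla u^j$. For type (A) we use the parameters $\delta_j=2^{-j}\min(1,\delta/C_*)$, which gives $M(b)\leq\delta$.

\emph{Point (1).} Take type (A), $N_j=j^2+1$ and $\lambda_j=\eta_j^{-j}$, with $\eta_j^{-1}\geq j\,C_{j,N_j,\delta_j}$. Then $\norm{u^j(T_j)}_{L^2}\geq\eta_j^{-1}\lambda_j^j$. For $k\leq j$ this is at least $j$ times the parenthesis in \eqref{apriori}. Since $T_j\to0$, \eqref{apriori} fails for all $C,k,T_0$.

On $\supp b^j$ we have
\begin{equation}\label{decayj}
\jb x\leq\lambda_j^{1+1/j},\qquad|\partial^\gamma b^j|\leq C_\gamma\lambda_j^{-1+(4+|\gamma|)/j}.
\end{equation}
For fixed $\gamma$ and $\eps$ this gives \eqref{almost} on all but finitely many blocks. The remaining blocks only affect the constant.

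\emph{Point (2).} Make the same choices with type (B), and translate $b^j$ and $u^j$ by $4^j\lambda_je_2$. If $\eta_j$ decreases fast enough, \eqref{decayj} still holds. Moreover, for $i<j$, every line joining $\supp b^i$ to $\supp b^j$ then has slope $dx_2/dx_1$ in $[\frac34 4^j,\frac32 4^j]$. These intervals are disjoint, so no line meets three blocks. Hence $\sup_\ell\int_\ell|b|\leq2C_*$.

\emph{Point (3).} We may assume $\omega(\rho)\leq\jb\rho$, so that \eqref{omega} implies $b\in C_b^\infty$. Take type (A), $N=1$ and $\eta_j^{-1}\geq j\,C_{0,1,\delta_j}$. Then \eqref{apriori} fails for $k=0$, whatever the values $\lambda_j\geq\eta_j^{-4}$. Choose them so large that $\omega(\lambda_j/2)\geq\eta_j^{-j}$. On $\supp b^j$ we have $\lambda_j/2\leq|x|\leq\jb x\leq2\lambda_j$. Thus \eqref{omega} holds with constant $2C_\gamma$ on all blocks with $j\geq4+|\gamma|$, which concludes the proof. \qed

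\subsection{Proof of Proposition \ref{prop:block}}

\subsubsection{The Ansatz}
Put $\tau=\eta$ for type (A) and $\tau=\eta^2$ for type (B). We use the variables
\[
s=\frac{x_1-\lambda}{2\lambda\tau},\qquad y=\frac{x_2}{\eta},\qquad r=s-\frac t\tau,\qquad z=(x_3,\dots,x_n),
\]
where $z$ is absent if $n=2$, and the abbreviations
\[
Y=y-s^2,\qquad\sigma=\eta^{-3}s,\qquad\kappa=\lambda^{-2}\eta^{-8}\in(0,1].
\]
For a non-negative $\phi\in C_0^\infty((-1,1))$, let
\[
V(s,y)=\phi(Y)\big(1+\eta^{-3}\cos\sigma\big)\ \text{ for type (A)},\qquad V(s,y)=\phi(Y)\ \text{ for type (B)}.
\]
For type (A) we take $\phi=\delta\phi_0$, where $\phi_0\not\equiv0$ is fixed and $0\leq\phi_0\leq1$. For type (B), $\phi$ is given by Lemma \ref{lem:stark} below.

Where $b=-(\lambda\tau)^{-1}Ve_1$, the chain rule gives, for $W=W(s,y,r,z)$,
\begin{equation}\label{chain}
\tau(\partial_t-i\Delta-ib\cdot\nabla)\big(e^{i\lambda x_1-i\lambda^2t}W\big)=e^{i\lambda x_1-i\lambda^2t}\,\mathcal QW,\qquad \mathcal Q=\mathcal Q_0+\tau\mathcal R.
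\end{equation}
Here, with $\partial=\partial_s+\partial_r$,
\[
\mathcal Q_0=\partial_s-i\tau\eta^{-2}\partial_y^2-V,\qquad
\mathcal R=-i\Delta_z-\frac{i\kappa}4\Big(\frac{\eta^4}{\tau}\Big)^2(\partial-2V)\partial .
\]
Fix $a_0\in C_0^\infty(\{0<r<1,\ |z|<1\})$ with $\norm{a_0}_{L^2}=1$. Let $\E$ be the space of finite sums of terms
\[
s^{j_1}\eta^{j_2}\kappa^{j_3}\,e^{il\sigma}\,v(Y)\,\partial_{r,z}^\nu a_0(r,z),\qquad j_1,j_2,j_3\in\mathbb N,\quad l\in\mathbb Z,\quad v\in\sr(\R).
\]
For type (B) only $l=0$ is allowed. When computing in $\E$ we regard $s,\sigma,Y,\eta,\kappa$ as independent variables, and substitute their values at the end.

\begin{lemma}\label{lem:wkb}
For each type there are $m>0$ and $\psi\in\sr(\R)$ with $\norm\psi_{L^2}=1$, depending only on $\phi$, and a function $\Psi(s,y)$ with $|\RE\Psi-ms|\leq1$, such that:
\begin{enumerate}
\item the operators $\eta^4\tau^{-1}\partial$, $\partial_y$ and $\mathcal R$ preserve $e^\Psi\E$;
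\item for every $J$ there is $U\in a_0\psi+\eta\E$ with $\mathcal Q(e^\Psi U)\in\eta^Je^\Psi\E$.
\end{enumerate}
\end{lemma}

The lemma is proved in Sections \ref{sec:A} and \ref{sec:B}.

\subsubsection{The estimates}
Put
\[
s_*=\frac Nm\log\frac1\eta,\qquad T=\tau s_*,
\]
and take $\eta$ so small that $1\leq s_*\leq\eta^{-1/4}$. Let $\chi_1(s)$ equal $1$ on $[0,s_*+1]$ and vanish outside $[-1,s_*+2]$, with derivatives bounded independently of $s_*$. Let $\chi_2(z)$ equal $1$ for $|z|\leq1$ and vanish for $|z|\geq2$. Both cut-offs are smooth with values in $[0,1]$. With $U$ given by Lemma \ref{lem:wkb} for $J=N+3$, define
\[
b=-\frac{\chi_1(s)\chi_2(z)V(s,y)}{\lambda\tau}\,e_1,\qquad
u=4(\lambda\tau\eta)^{-1/2}e^{i\lambda x_1-i\lambda^2t}e^\Psi U.
\]

\emph{Point (1).} For $0\leq t\leq T$ we have $0\leq s\leq s_*+1$ and $|z|\leq1$ on $\supp u(t)$. So the cut-offs equal $1$ there and \eqref{chain} applies. The support properties follow from the inequalities $2\tau(s_*+2)\leq\frac14$ and $\eta(1+(s_*+2)^2)\leq1$, which hold for small $\eta$. We have $|b|\lesssim\lambda^{-1}\eta^{-4}$. A derivative in $x_2$ costs a factor $O(\eta^{-1})$. The other derivatives cost $O(1)$, because $\lambda\geq\eta^{-4}$.

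\emph{Point (2).} Segments orthogonal to $e_1$ have zero circulation. On any other segment $y$ and $z$ are affine functions of $s$. Put
\[
h(s)=\chi_1(s)\,\chi_2(z(s))\,\phi(y(s)-s^2).
\]
The set where a monic quadratic polynomial has modulus at most $1$ has measure at most $2\sqrt2$. Such a polynomial also has two intervals of monotonicity. Therefore
\[
\norm h_{L^1}+\norm h_{L^\infty}+\norm{h'}_{L^1}\leq C\norm\phi_{C^1},
\]
uniformly in the segment and in all parameters.

For type (A) the circulation equals $-2\int_Ih(s)(1+\eta^{-3}\cos(\eta^{-3}s))\,ds$ for some interval $I$. One integration by parts in the second term shows that it is $O(\delta)$.

For type (B), let $\ell$ have unit direction $e$. If $|e\cdot e_1|\geq\frac12$, then $\int_\ell|b|\leq4\norm h_{L^1}$. Otherwise $\ell$ meets $\supp b$ in a set of bounded length, and $|b|\lesssim1$.

\emph{Point (3).} At fixed $t$ we have $dx=2\lambda\tau\eta\,dr\,dY\,dz$. Hence, for a fixed $F\in\E$ and $0\leq t\leq T$,
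\[
(\lambda\tau\eta)^{-1/2}\norm{e^\Psi F}_{L^2_x}\leq C(1+t/\tau)^Ce^{mt/\tau}.
\]
By Lemma \ref{lem:wkb}(1), an $x$-derivative of $e^{i\lambda x_1}e^\Psi F$ is a combination of functions of the same form, with coefficients at most $\lambda$. So $\norm{u(0)}_{H^k}\leq C\lambda^k$. Since $e^{ms_*}=\eta^{-N}$ and $\tau\geq\eta^2$, \eqref{chain} gives
\[
\norm{(\partial_t-i\Delta-ib\cdot\nabla)u}_{H^k}\leq C\lambda^k\eta^{J-2-N}s_*^C=C\lambda^k\eta\, s_*^C\leq C'\lambda^k.
\]
At $t=T$ we have $s\geq s_*$ on the support of $u$. As $U\in a_0\psi+\eta\E$,
\[
\norm{u(T)}_{L^2}\geq4\sqrt2\,e^{-1}\eta^{-N}\big(1-C\eta s_*^C\big)\geq\eta^{-N}
\]
for small $\eta$. \qed

\subsection{Gauge transform and the blocks of type (A)}\label{sec:A}
Consider the self-adjoint operator
\[
\mathcal H=\partial_Y^2+\tfrac12\phi'(Y)^2\quad\text{on }L^2(\R).
\]
Its essential spectrum is $(-\infty,0]$. Its quadratic form on $e^{-Y^2/\rho^2}$ tends to $\frac12\int\phi'^2>0$ as $\rho\to\infty$. So the top of its spectrum is a simple eigenvalue $E>0$, with a positive normalized eigenfunction $\psi$.

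If $w\in H^2$ and $(E-\mathcal H)w=v\in\sr$, then $w$ is smooth and
\[
w=(E-\partial_Y^2)^{-1}\big(\tfrac12\phi'^2w+v\big)\in\sr.
\]
Thus $\psi\in\sr$, and $(E-\mathcal H)w=v$ has a solution in $\sr$ whenever $v\in\sr$ is orthogonal to $\psi$. Put
\[
m=\int\phi\,\psi^2\,dY>0,\qquad\Psi=\phi(Y)\sin\sigma+\Big(\frac{iE}\eta+m\Big)s.
\]
The first term of $\Psi$ is the gauge. After conjugation by $e^\Psi$, the derivatives $\partial_y$ and $\partial_s$ act on $\E$ respectively as
\[
D=\partial_Y+\phi'\sin\sigma\qquad\text{and}\qquad\eta^{-3}(\partial_\sigma+\phi\cos\sigma)+\frac{iE}\eta+m+\partial_s-2sD.
\]
This proves point (1) of Lemma \ref{lem:wkb}. The term $\eta^{-3}\phi\cos\sigma$ cancels the oscillating part of $V$, and we obtain
\[
\mathcal P:=\eta^3e^{-\Psi}\mathcal Qe^\Psi=\partial_\sigma+i\eta^2(E-D^2)+\eta^3(\partial_s-2sD+m-\phi)+\eta^4e^{-\Psi}\mathcal Re^\Psi.
\]
For this gauge the expansion \eqref{BCH} of $\partial_Y^2$ stops at the double bracket:
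\[
D^2=\partial_Y^2+\sin\sigma\,(2\phi'\partial_Y+\phi'')+\sin^2\sigma\,\phi'^2.
\]
The mean of $D^2$ in $\sigma$ is therefore $\mathcal H$.

Let $F\in\E$, with mean $[F]$ in $\sigma$, and put
\[
a=\varepsilon a_0+\int_0^s\!\!\int_\R[F]\,\psi\,dY\,ds',\qquad\varepsilon\in\{0,1\}.
\]
We claim that there is $U_F\in a\psi+\eta\E$ such that
\begin{equation}\label{step}
\mathcal PU_F-\eta^3F\in\eta^4\E.
\end{equation}
We look for $U_F=a\psi+\eta U_1+\eta^2U_2+\eta^3U_3$, with $U_1$ independent of $\sigma$. It suffices to solve
\begin{align*}
\partial_\sigma U_2&=-i(E-D^2)(a\psi),\\
\partial_\sigma U_3&=F-i(E-D^2)U_1-(\partial_s-2sD+m-\phi)(a\psi).
\end{align*}
These equations have solutions in $\E$ if their right hand sides have mean zero in $\sigma$. For the first, this is the identity $\mathcal H\psi=E\psi$. For the second, the condition reads
\[
i(E-\mathcal H)U_1=[F]-(\partial_sa)\psi+2sa\psi'-(m-\phi)a\psi.
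\]
The right hand side is orthogonal to $\psi$, by the definitions of $a$ and $m$ and because $\int\psi\psi'=0$. So $U_1$ exists in $\E$, and \eqref{step} follows.

Taking $F=0$ and $\varepsilon=1$ gives $U\in a_0\psi+\eta\E$ with $\mathcal PU\in\eta^4\E$. Suppose now that $\mathcal PU=\eta^jF$ with $j\geq4$, and take $U_F$ with $\varepsilon=0$. Then $U-\eta^{j-3}U_F$ still lies in $a_0\psi+\eta\E$, and $\mathcal P$ maps it into $\eta^{j+1}\E$. Iterating proves Lemma \ref{lem:wkb} for type (A). \qed

\subsection{The blocks of type (B)}\label{sec:B}
Here the gain alone confines the wave.

\begin{lemma}\label{lem:stark}
There is a non-negative $\phi\in C_0^\infty((-1,1))$ such that the operator $\mathcal A=i(\partial_Y^2-Y)+\phi$ has an eigenvalue $\Lambda$ with $\RE\Lambda>0$ and an eigenfunction $\psi\in\sr$. Moreover $\partial_s+\Lambda-\mathcal A$ is surjective on polynomials in $s$ with coefficients in $\sr$.
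\end{lemma}

\begin{proof}
\emph{Step 1: no linear potential.} Let $\phi_1\in C_0^\infty((-1,1))$ be even and non-negative, with $\int_0^1\phi_1=1$. For $g>0$ and $k\in\mathbb C$ small, let $v$ be the even solution of
\[
v''=(k^2+ig\phi_1)v,\qquad v(0)=1.
\]
Then $v'(1)+kv(1)=k+ig+O(|k|^2+g^2)$. By the implicit function theorem this vanishes for some $k=-ig+O(g^2)$. For that $k$, the function $v$ is a multiple of $e^{-k|Y|}$ on $|Y|\geq1$. Multiplying the equation by $\bar v$, integrating over $(0,1)$ and taking real parts gives
\begin{align*}
-\RE k\,|v(1)|^2&=\int_0^1|v'|^2+\RE(k^2)\int_0^1|v|^2\\
&=g^2\bigg[\int_0^1\Big(\int_0^Y\phi_1\Big)^2dY-1\bigg]+O(g^3).
\end{align*}
The bracket is negative, so $\RE k>0$ for small $g$, which we now fix. Then $v$ is an $L^2$ eigenfunction of $i\partial_Y^2+g\phi_1$. Its eigenvalue $ik^2$ has real part $\int g\phi_1|v|^2/\int|v|^2>0$.

\emph{Step 2: a weak linear potential.} Let $\mathcal H_\eps=\partial_Y^2-\eps Y$. Its unitary group is given by the Avron--Herbst formula \cite{AH77}:
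\[
(e^{is\mathcal H_\eps}w)(Y)=e^{-i\eps sY-i\eps^2s^3/3}\,(e^{is\partial_Y^2}w)(Y+\eps s^2).
\]
Schwartz seminorms grow polynomially under this group, and its kernel has modulus $(4\pi s)^{-1/2}$. So for $\RE\zeta>0$ the resolvent
\[
R_\eps(\zeta)=(\zeta-i\mathcal H_\eps)^{-1}=\int_0^\infty e^{-\zeta s}e^{is\mathcal H_\eps}\,ds
\]
preserves $\sr$. Its kernel is $O((\RE\zeta)^{-1/2})$, holomorphic in $\zeta$, and continuous in $(\eps,\zeta,Y,Y')$ by dominated convergence.

Hence $K_\eps(\zeta)=g\phi_1R_\eps(\zeta)$ is Hilbert--Schmidt on $L^2(-1,1)$. The regularized determinant $\det_2(1-K_\eps(\zeta))$ is continuous in $(\eps,\zeta)$, holomorphic in $\zeta$, and tends to $1$ as $\RE\zeta\to\infty$. Its zeros are the eigenvalues of $i\mathcal H_\eps+g\phi_1$ in the right half-plane. By Step 1 and Hurwitz's theorem it has a zero for some $\eps\in(0,1)$. Furthermore the resolvent
\[
(\zeta-i\mathcal H_\eps-g\phi_1)^{-1}=R_\eps+R_\eps(1-K_\eps)^{-1}g\phi_1R_\eps
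\]
is meromorphic in this half-plane, by the analytic Fredholm theorem. A dilation of $Y$ reduces to $\eps=1$, with $\phi(Y)=\eps^{-2/3}g\phi_1(\eps^{-1/3}Y)$. This defines $\phi$ and $\Lambda$.

\emph{Step 3: solvability.} If $w$ is in the domain of $\mathcal A$ and $(\Lambda-\mathcal A)w=v\in\sr$, then $w$ is smooth and $w=R_1(\Lambda)(\phi w+v)\in\sr$. In particular $\psi\in\sr$. For $v\in\sr$, expand
\[
(\zeta-\mathcal A)^{-1}v=\sum_{l\geq-l_0}(\zeta-\Lambda)^lv_l,
\]
and put $v_l=0$ for $l<-l_0$. Then $(\Lambda-\mathcal A)v_l+v_{l-1}$ equals $v$ for $l=0$ and vanishes otherwise. By induction every $v_l$ lies in $\sr$, and for $j\in\mathbb N$,
\[
(\partial_s+\Lambda-\mathcal A)\sum_{l\leq j}\frac{s^{j-l}}{(j-l)!}\,v_l=\frac{s^j}{j!}\,v.\qedhere
\]
\end{proof}

We now prove Lemma \ref{lem:wkb} for type (B). Normalize $\psi$, and put $m=\RE\Lambda$ and $\Psi=\Lambda s+i(sY+s^3/3)$. Point (1) holds because $\Psi$ is a polynomial. A direct computation gives, on $\E$,
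\[
e^{-\Psi}\mathcal Qe^\Psi=\partial_s+\Lambda-\mathcal A+\eta^2e^{-\Psi}\mathcal Re^\Psi.
\]
Thus $U=a_0\psi$ has an error in $\eta^2\E$. Suppose that the error is $\eta^jF$ with $j\geq2$. By Lemma \ref{lem:stark} there is $U_F\in\E$ with $(\partial_s+\Lambda-\mathcal A)U_F=F$, and $U-\eta^jU_F$ has an error in $\eta^{j+2}\E$. Iterating proves point (2). \qed

\section{Well-posedness at the critical decay}

\subsection{Symbol classes}
Assume \eqref{crit} and $M=M(b)<\infty$. We write
\[
\beta=\RE b,\qquad\X=\xi\cdot\nabla_x,\qquad\mu(x,\xi)=\Big(1+\frac{|\xi|^2}{\jb x^2}\Big)^{1/2}.
\]
Let $S^m$ be the class of smooth symbols such that
\begin{equation}\label{class}
|\partial_x^\gamma\partial_\xi^\nu a|\leq C_{\gamma,\nu}\,\mu^{m+\frac18|\gamma|-\frac38|\nu|},
\end{equation}
and let $\op$ denote the Weyl quantization. By \eqref{crit}, $b\cdot\xi\in S^1$. The calculus of these classes is recalled in Appendix \ref{app}. In it, a commutator gains a factor $\mu^{-1/4}$. The generator of the gauge is given by the next proposition, which is proved in Section \ref{sec:symbol}.

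\begin{proposition}\label{prop:symbol}
There are a real symbol $p\in S^0$ and a constant $C$ such that $\X p\in S^1$ and
\[
\beta\cdot\xi-2\X p\geq\tfrac1{32}\mu^{15/16}-C.
\]
\end{proposition}

\subsection{Proof of Theorem \ref{th:pos}}
Necessity is part of Theorem \ref{th:Miz}. We prove sufficiency.

\subsubsection{Gauge transform}
The operator $P=\op(p)$ is bounded on every $H^k$. Its flow $e^{\rho P}$ is therefore a group of isomorphisms of every $H^k$. Write
\[
L=L_0+c_1,\qquad L_0=i\Delta-\op(b\cdot\xi),\qquad c_1\in C_b^\infty.
\]
Formula \eqref{BCH} with $A=L_0$ is Taylor's formula for $\rho\mapsto e^{\rho P}L_0e^{-\rho P}$ in $\mathscr L(H^2,L^2)$. Since $|\xi|^2$ is quadratic, $[P,i\Delta]=\op(2\X p)$ exactly. By Theorem \ref{th:calc},
\[
\Lie_PL_0\in\op(2\X p)+\op S^{3/4},\qquad\Lie_P^jL_0\in\op S^{(5-j)/4}\quad(j\geq1).
\]
In particular $\Lie_P^5L_0$ is bounded on $L^2$. Taking $N=4$ in \eqref{BCH}, we find
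\begin{equation}\label{conj}
e^PLe^{-P}=i\Delta-\op\big(b\cdot\xi-2\X p+r\big)+B,\qquad r\in S^{3/4},\quad B\in\mathscr L(L^2).
\end{equation}

\subsubsection{Energy estimate}
The real part of the symbol in \eqref{conj} is
\[
a=\beta\cdot\xi-2\X p+\RE r\in S^1.
\]
By Proposition \ref{prop:symbol}, $a\geq\mu^{7/8}-C$. So $\op(a)$ is bounded below, by Lemma \ref{lem:garding}. By density,
\[
\RE\big(e^PLe^{-P}v,v\big)_{L^2}\leq C\norm v_{L^2}^2,\qquad v\in H^2.
\]
The operator $\jb D^kL\jb D^{-k}-L$ is bounded on $L^2$, since $b,c\in C_b^\infty$. Gronwall's lemma applied to $v=e^P\jb D^ku$ now gives, for $t\geq0$ and $u\in C^1_tH^k\cap C_tH^{k+2}$,
\begin{equation}\label{energy}
\norm{u(t)}_{H^k}\leq C_ke^{C_kt}\Big(\norm{u(0)}_{H^k}+\int_0^t\norm{(\partial_t-L)u}_{H^k}\,dt'\Big).
\end{equation}
The change $u(t)\mapsto\bar u(-t)$ replaces $b$ by $\bar b$. The operator $-L^*$ has the same form as $L$, with $b$ replaced by $-\bar b$. Both fields satisfy our hypotheses. So \eqref{energy} holds in both time directions, for the equation and for its adjoint, and for every $k\in\R$. Existence and uniqueness in $C_tH^k$ follow by the usual duality argument, as in \cite[Theorem 23.1.2]{Ho85}. The bound on $e^{tL}$ follows from \eqref{energy}. \qed

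\section{The generator of the gauge: proof of Proposition \ref{prop:symbol}}\label{sec:symbol}

Incoming and outgoing rays are distinguished by the sign of
\[
\theta(x,\xi)=\frac{x\cdot\xi}{\mu\jb x^2}\in(-1,1).
\]
Since $\mu\jb x=(1+|x|^2+|\xi|^2)^{1/2}$, we have for every $m\in\R$
\begin{equation}\label{tame}
|\partial_x^\gamma\partial_\xi^\nu\theta|+\mu^{-m}|\partial_x^\gamma\partial_\xi^\nu\mu^m|\lesssim\jb x^{-|\gamma|}(\mu\jb x)^{-|\nu|}.
\end{equation}
In particular $\theta\in S^0$ and $\mu^m\in S^m$. Direct differentiation gives
\begin{equation}\label{flow}
\X\mu=-(\mu^2-1)\theta,\qquad\X\theta=\mu(1-\theta^2)-\frac{1+\theta^2}\mu.
\end{equation}
For a large $R$ depending on $M$, we use the outgoing regions
\[
\Omega=\{\theta>\tfrac14,\ \mu>R\},\qquad\Omega'=\{\theta>\tfrac13,\ \mu>2R\}.
\]

\subsection{The primitive and its sup-convolution}
We start from the damped primitive
\[
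G(x,\xi)=-\int_0^\infty e^{-t}\,\beta(x+t\xi)\cdot\xi\,dt.
\]
Integration by parts in $t$ gives
\begin{equation}\label{G}
|G|\leq M,\qquad\X G=\beta\cdot\xi+G.
\end{equation}
This is the only place where Mizohata's condition is used. If $x\cdot\xi\geq0$, then $\jb{x+t\xi}\gtrsim\jb x+t|\xi|$, and \eqref{crit} yields
\begin{equation}\label{gradG}
|\nabla_xG(x,\xi)|\lesssim\int_0^\infty\frac{e^{-t}|\xi|}{\jb x+t|\xi|}\,dt\lesssim\log(2\mu).
\end{equation}
Now define
\[
F(x,\xi)=\sup_{\xi'\in\R^n}\Big\{G(x,\xi')-\mu(x,\xi)^{-1/2}|\xi'-\xi|\Big\}.
\]

\begin{lemma}\label{lem:F}
The function $F$ is locally Lipschitz and $|F|\leq M$. If $R$ is large, then almost everywhere in $\Omega$,
\[
|\nabla_xF|\lesssim\log\mu,\qquad|\nabla_\xi F|\lesssim\mu^{-1/2},\qquad-C\mu\leq\X F\leq\beta\cdot\xi+C\mu^{1/2}\log\mu.
\]
\end{lemma}

\begin{proof}
Comparing with $\xi'=\xi$ and using \eqref{G}, we see that $|F|\leq M$, that the supremum is attained, and that every maximizer satisfies
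\begin{equation}\label{max}
|\xi'-\xi|\leq2M\mu^{1/2}.
\end{equation}
Locally $F$ is therefore a supremum of uniformly Lipschitz functions.

Let $(x,\xi)\in\Omega$ be a point of differentiability and let $\xi'$ be a maximizer there. We have $x\cdot\xi\geq\mu\jb x^2/4$. So for large $R$, \eqref{max} gives $x\cdot\xi'\geq0$ and $\mu(x,\xi')\leq2\mu$, and \eqref{gradG} applies at $(x,\xi')$.

With $\xi'$ frozen, the function in braces touches $F$ from below at $(x,\xi)$. It is smooth in $x$ and Lipschitz in $\xi$. Hence
\begin{align*}
\nabla_xF&=\nabla_xG(x,\xi')-|\xi'-\xi|\,\nabla_x\mu^{-1/2},\\
|\nabla_\xi F|&\leq\mu^{-1/2}+|\xi'-\xi|\,|\nabla_\xi\mu^{-1/2}|.
\end{align*}
The two gradient bounds follow from \eqref{tame} and \eqref{max}. Next, by \eqref{G},
\begin{align*}
\xi\cdot\nabla_xG(x,\xi')&=\beta(x)\cdot\xi'+G(x,\xi')+(\xi-\xi')\cdot\nabla_xG(x,\xi')\\
&=\beta(x)\cdot\xi+O(\mu^{1/2}\log\mu).
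\end{align*}
Finally $\theta>0$, so \eqref{flow} gives $0\leq\X\mu^{-1/2}\leq\mu^{1/2}$. The penalty thus contributes to $\X F$ a term between $-2M\mu$ and $0$.
\end{proof}

\subsection{Regularization}

\begin{lemma}\label{lem:smooth}
If $R$ is large, there is a real smooth function $\tilde F$ on $\Omega'$ such that $\tilde F$ and $\X\tilde F$ satisfy \eqref{class} on $\Omega'$, with $m=0$ and $m=1$ respectively, and
\[
\X\tilde F\leq\beta\cdot\xi+C\mu^{7/8}\log\mu.
\]
\end{lemma}

\begin{proof}
Let $A$ be locally bounded and let $k$ be smooth and supported in the unit ball of $\R^{2n}$. With $\mu=\mu(x,\xi)$, put
\[
A^k(x,\xi)=\iint A(x',\xi')\,k(y,\zeta)\,dy\,d\zeta,\qquad x'=x+\mu^{-1/8}y,\quad\xi'=\xi+\mu^{3/8}\zeta.
\]
By \eqref{tame}, $\theta$ and $\log\mu$ change by $O(\mu^{-1/8})$ between $(x,\xi)$ and $(x',\xi')$. So $(x',\xi')\in\Omega$ when $(x,\xi)\in\Omega'$ and $R$ is large. We can also write
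\[
A^k(x,\xi)=\mu^{-n/4}\iint A(x',\xi')\,k\big(\mu^{1/8}(x'-x),\mu^{-3/8}(\xi'-\xi)\big)\,dx'\,d\xi'.
\]
In this form no derivative falls on $A$. By \eqref{tame}, if $|A|\lesssim\mu^m$ on $\Omega$, then $A^k$ satisfies \eqref{class} on $\Omega'$.

Take $k\geq0$ with integral $1$ and put $\tilde F=F^k$. Since $F$ is locally Lipschitz, we may differentiate the first formula under the integral. Using $\xi=\xi'-\mu^{3/8}\zeta$, we get
\[
\X\tilde F=(\X F)^k+\sum_{j=1}^n\Big[-\mu^{3/8}(\partial_{x_j}F)^{\zeta_jk}+(\X\mu^{-1/8})(\partial_{x_j}F)^{y_jk}+(\X\mu^{3/8})(\partial_{\xi_j}F)^{\zeta_jk}\Big].
\]
By \eqref{flow}, $\X\mu^m\in S^{m+1}$. By Lemma \ref{lem:F}, every term therefore satisfies \eqref{class} with $m=1$. The three terms in the bracket are of size $O(\mu^{3/8}\log\mu)$, $O(\mu^{7/8}\log\mu)$ and $O(\mu^{7/8})$ respectively.

For the first term we use $k\geq0$, the upper bound for $\X F$, and the following consequence of \eqref{crit}:
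\[
|\beta(x')\cdot\xi'-\beta(x)\cdot\xi|\lesssim\mu\,|x'-x|+|\xi'-\xi|\lesssim\mu^{7/8}.\qedhere
\]
\end{proof}

\subsection{Gluing the incoming and outgoing regions}
Let $\chi$ be smooth with values in $[0,1]$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[\frac34,\infty)$. Put
\[
\chi_\pm=\chi(\pm\theta)\,\chi\Big(\frac\mu{6R}\Big),\qquad\mathcal T=\{|\theta|\leq\tfrac34\}\cup\{\mu\leq5R\}.
\]
Then $\chi_\pm\in S^0$ and $\supp\chi_+\subset\Omega'$. The symbols $\X\chi_\pm\in S^1$ and $1-\chi_+-\chi_-$ are supported in $\mathcal T$.

Let $p_+=\chi_+\tilde F$. Let $p_+^\sharp$ be the same symbol built from $-\beta$, and put $p_-(x,\xi)=-p_+^\sharp(x,-\xi)$. Then
\[
\X p_-(x,\xi)=(\X p_+^\sharp)(x,-\xi).
\]
By Lemma \ref{lem:smooth}, $p_\pm\in S^0$, $\X p_\pm\in S^1$ and
\[
\X p_\pm\leq\chi_\pm\,\beta\cdot\xi+C\mu^{7/8}\log(2\mu)+C\mu\mathbf 1_{\mathcal T}.
\]
On $\mathcal T$ we have $\mu\leq3\mu(1-\theta^2)+5R$. Since $|\beta\cdot\xi|\lesssim\mu$, there is a constant $K>0$ such that
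\begin{equation}\label{glue}
\X(p_++p_-)\leq\beta\cdot\xi+K\mu(1-\theta^2)+C\mu^{7/8}\log(2\mu).
\end{equation}

The last two terms are absorbed by the escape function $q=\theta\,(K+\mu^{-1/16})\in S^0$. By \eqref{flow}, $\X q\in S^1$ and
\begin{align*}
\X q&=(K+\mu^{-1/16})\,\mu(1-\theta^2)+\tfrac1{16}\theta^2\mu^{15/16}+O(1)\\
&\geq K\mu(1-\theta^2)+\tfrac1{16}\mu^{15/16}-C.
\end{align*}
Put $p=\frac12(p_++p_--q)$. Together with \eqref{glue}, this gives
\[
\beta\cdot\xi-2\X p\geq\tfrac1{16}\mu^{15/16}-C\mu^{7/8}\log(2\mu)-C\geq\tfrac1{32}\mu^{15/16}-C'.
\]
Proposition \ref{prop:symbol} is proved. \qed

\appendix
\section{Weyl calculus}\label{app}

In H\"ormander's notation \cite[Chapter 18]{Ho85}, $S^m=S(\mu^m,g)$, where
\[
g=\mu^{1/4}|dx|^2+\mu^{-3/4}|d\xi|^2,\qquad g^\sigma=\mu^{3/4}|dx|^2+\mu^{-1/4}|d\xi|^2.
\]
The Planck function is $\mu^{-1/4}\leq1$. We check that $g$ and the weights $w=\mu$ and $w=\jb\xi$ are admissible.

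Both weights satisfy $w\geq\mu\geq1$, are $1$-Lipschitz in $\xi$, and obey $w(x',\xi)\lesssim\jb{x-x'}\,w(x,\xi)$. Slow variation follows. For temperance, let $w=w(x,\xi)$ and
\[
d=1+g^\sigma_{(x,\xi)}(x-x',\xi-\xi')^{1/2}\gtrsim\jb{x-x'}+w^{-1/8}|\xi-\xi'|.
\]
If $|\xi-\xi'|\leq w/2$, then $w(x,\xi')$ is comparable to $w$. Otherwise $w^{7/8}\lesssim d$, and both $w$ and $w(x,\xi')$ lie between $1$ and $Cd^2$. In either case $(w(x',\xi')/w)^{\pm1}\lesssim d^3$. The following results therefore apply.

\begin{theorem}[{\cite[Theorems 18.5.4, 18.6.3 and 18.6.7]{Ho85}}]\label{th:calc}
Let $a\in S^m$ and $a'\in S^{m'}$.
\begin{itemize}
\item Composition: $\op(a)\op(a')-\op(aa')\in\op S^{m+m'-1/4}$.
\item Continuity: if $m\geq0$, then $\op(a)$ is bounded from $H^{k+m}$ to $H^k$ for all $k\in\R$.
\item Sharp G\aa rding inequality: if $m=\frac14$ and $a\geq0$, then $\op(a)\geq-C$ on $\sr$.
\end{itemize}
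\end{theorem}

The second point follows from $L^2$ continuity by composing with powers of $\jb D$, because $\mu\leq\jb\xi$. We need the following consequence for symbols of higher order.

\begin{lemma}\label{lem:garding}
Let $a\in S^m$ be real, with $a\geq c_0\mu^{m-1/8}-C$ for some $c_0>0$. Then $\op(a)$ is bounded below on $\sr$.
\end{lemma}

\begin{proof}
For $m\leq0$ the operator is bounded. Let $m>0$, and put
\[
a_1=a+C-c_0\mu^{m-1/8}\geq0,\qquad w=\mu^{(m-1/4)/2}.
\]
Since $w^{-2}a_1\in S^{1/4}$, Theorem \ref{th:calc} gives, for some $C'$ and some real $r\in S^{m-1/4}$,
\[
0\leq\op(w)\big(\op(w^{-2}a_1)+C'\big)\op(w)=\op(a_1+r).
\]
Hence $\op(a)+C\geq\op(c_0\mu^{m-1/8}-r)$. The last symbol satisfies the hypothesis of the lemma with $m$ replaced by $m-\frac18$. After finitely many steps we reach $m\leq0$.
\end{proof}

\end{document}
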